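\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{sectsty}
\allsectionsfont{\sffamily}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\Ent}{\mathsf S}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\arcoth}{arcoth}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\sc Sharp Young inequalities for the dual convolution\\ of the Heisenberg group}
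\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
De Palma, Trevisan, Giovannetti and Ambrosio (J.\ Math.\ Phys., 2018) conjectured that thermal states determine the best constant in Young's inequality for the bosonic beam splitter and amplifier, and also the Schatten $p\to q$ norms of phase-insensitive Gaussian channels. We prove both conjectures, for all exponents in $[1,\infty]$ and any number of modes.

The beam splitter is a fibre of the dual convolution of the Heisenberg group, which Choi and Ghandehari (JFA, 2015) used to construct a derivation on its Fourier algebra. On the group side it becomes a pointwise product. The Leibniz rule for that product evaluates the second variation at a maximizer in a distinguished direction, and an interpolation theorem for quadratic forms shows that this direction must vanish. This forces the maximizer to be thermal.
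\end{abstract}

\section{Introduction}

Gaussian functions determine the best constant in Young's convolution inequality on $\R^n$ \cite{Bec,BL}, and the $L^p\to L^q$ norms of positive Gaussian kernels \cite{Lieb}. Both statements have natural counterparts in which functions are replaced by operators on Fock space and Lebesgue norms by Schatten norms. These counterparts have been harder to reach: the classical proofs rely on rearrangement or on tensorization, and neither is generally available for operators on several modes.

We need a little notation. Let $a_1,\dots,a_n$ be the annihilation operators on the Fock space of $n$ modes, let $N=\sum_l a_l^*a_l$, and let $D(\zeta)=\exp\sum_l(\zeta_la_l^*-\bar\zeta_la_l)$ for $\zeta\in\C^n$. For real $t\ne0$ and a trace-class operator $X$ put
\[
\pi_t(\zeta)=\begin{cases}D(t^{1/2}\zeta)&(t>0),\\ D(|t|^{1/2}\bar\zeta)&(t<0),\end{cases}
\qquad f^t_X(\zeta)=\Tr(X\pi_t(\zeta)).
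\]
The $\pi_t$ are the Schr\"odinger representations of the Heisenberg group, with the central variable suppressed. For $\lambda>0$, $\lambda\neq1$, there is a unitary $W$ with $\pi_\lambda\otimes\pi_{1-\lambda}=W^*(\pi_1\otimes I)W$. Define
\begin{equation}\label{eq:star}
X\star_\lambda Y=(I\otimes\Tr)[W(X\otimes Y)W^*],\qquad\text{so that}\qquad f^1_{X\star_\lambda Y}=f^\lambda_X\,f^{1-\lambda}_Y .
\end{equation}
Up to normalization, this is the integrand in the formula of Choi and Ghandehari \cite[\S5]{CG} for the dual convolution of the Heisenberg group. In quantum optics it is the \emph{beam splitter} when $\lambda<1$. When $\lambda>1$ it is the \emph{amplifier}, up to a parity operation on $Y$ which affects no norm.

The \emph{thermal state} with $E\ge0$ photons per mode is $\omega_E=(E+1)^{-n}\big(\frac{E}{E+1}\big)^N$. Its Schatten norms are
\[
\norm{\omega_E}_p=w_p(E)^{-n},\qquad w_p(E)=\big((E+1)^p-E^p\big)^{1/p},\qquad w_\infty(E)=E+1.
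\]
Our first two theorems prove conjectures from \cite[\S V]{DTGA}.

\begin{thm}\label{t:young}
Let $\lambda>0$, $\lambda\ne1$, and $p,q,r\in[1,\infty]$. The best constant $C$ in the inequality
\[
\norm{X\star_\lambda Y}_r\le C\,\norm X_p\norm Y_q ,
\]
for trace-class operators on $n$ modes, is
\[
C=\Big(\sup_{E_1,E_2\ge0}\frac{w_p(E_1)\,w_q(E_2)}{w_r(E_0)}\Big)^n,\qquad 2E_0+1=\lambda(2E_1+1)+|1-\lambda|(2E_2+1).
\]
It is finite if and only if $1/p+1/q\ge1+1/r$.
\end{thm}

For real $\lambda\ne0$ and $\nu\ge|1-\lambda|$, let $\Phi_{\lambda,\nu}$ be the quantum channel on $n$ modes given by
\[
f^1_{\Phi_{\lambda,\nu}(X)}(\zeta)=e^{-\nu|\zeta|^2/2}f^\lambda_X(\zeta).
\]
These are the $n$-th tensor powers of the one-mode attenuators, amplifiers, additive noise channels and phase conjugators, with arbitrary thermal noise.

\begin{thm}\label{t:channel}
For $p,q\in[1,\infty]$,
\[
\sup_{X\neq0}\frac{\norm{\Phi_{\lambda,\nu}(X)}_q}{\norm X_p}=\Big(\sup_{E\ge0}\frac{w_p(E)}{w_q(E_0)}\Big)^n,\qquad 2E_0+1=|\lambda|(2E+1)+\nu .
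\]
In particular these norms are multiplicative under tensor powers.
\end{thm}

Several cases of Theorem~\ref{t:channel} were known. The case $p=1$ is due to Giovannetti, Holevo and Garc\'ia-Patr\'on \cite{GHG}, and the case $p=q$ to Frank and Lieb \cite{FL} and Holevo \cite{Hol}. De Palma, Trevisan and Giovannetti \cite{DTG} treated the quantum-limited attenuator and amplifier on one mode. Related logarithmic Sobolev inequalities are in \cite{BR}.

Work around Theorem~\ref{t:young} has mostly concerned its entropic limit, in which $p,q,r\to1$. This includes the quantum entropy power inequalities \cite{KS,DMG} and the sharper entropy photon-number inequality conjectured in \cite{GES}, to which we return below. In another direction, Qiu and Xiong \cite{QX} recently proved the sharp Hausdorff--Young inequality for the Weyl transform. Combined with H\"older's inequality, it applies to the scale-invariant exponents $1/p+1/q=1+1/r$ with $p,q\le2\le r$. See \cite{WY1,WY2} for sharp inequalities for functions on groups. To our knowledge, both conjectures were open for general exponents.

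The two theorems are cases of one multilinear statement. Let $m\ge2$, let $t_1,\dots,t_m$ be non-zero reals with sum $t_*$, and let $\nu\ge|t_*|$. With $d\zeta$ denoting $\pi^{-n}$ times Lebesgue measure, put
\[
\Lambda_\nu(X_1,\dots,X_m)=\int_{\C^n}e^{-\nu|\zeta|^2/2}\prod_{i=1}^m f^{t_i}_{X_i}(\zeta)\,d\zeta .
\]

\begin{thm}\label{t:main}
Let $p_1,\dots,p_m\in[1,\infty]$. The best constant in $|\Lambda_\nu(X_1,\dots,X_m)|\le C\prod_i\norm{X_i}_{p_i}$, for trace-class $X_i$, is $C=K^n$, where
\[
K=\sup_{E_1,\dots,E_m\ge0}\ \frac{2\prod_i w_{p_i}(E_i)}{\nu+\sum_i|t_i|(2E_i+1)} .
\]
It is finite if and only if $\sum_i(1-1/p_i)\le1$.
\end{thm}

\subsection*{Outline of the argument}
We borrow the division of labour in \cite{CG}. Identities are proved on the group side, where the product is pointwise and vector fields are derivations. Estimates are proved on the Fourier side, where the norms can be seen. The fusion rule connects the two.

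After damping $\Lambda_\nu$ so that a maximizer $(X_i)$ exists, we study the quadratic form $Q$ made of its mixed second derivatives at that point. Maximality bounds $Q$ from above. The fusion rule shows that $\Lambda_\nu$ is given by a positive operator, and this bounds $Q$ from below in two ways. Next, we apply to the coefficient function of each $X_i$ the first-order differential operator which would annihilate it if $X_i$ were the expected thermal operator. This produces a tuple $U=(U_i)$, and the Leibniz rule evaluates $Q(U)$ exactly.

The three bounds on $Q$ are not in a form that can be compared with this value. Theorem~\ref{t:interp} combines them into a lower bound that can, and the value violates that bound unless $U=0$. Section~\ref{s:max} carries out this argument, Section~\ref{s:interp} proves Theorem~\ref{t:interp}, and Section~\ref{s:final} deduces the results above.

\subsection*{Sources of the method}
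Gaussian damping as a way of obtaining maximizers goes back to Lieb \cite{Lieb}. The calculus of parallel sums and operator means is that of \cite{AT,KA}.

The closest precedent known to us is a 2026 preprint of OpenAI \cite{OAI}, announcing a proof of the entropy photon-number inequality. We cite it from memory and have not been able to consult it. As we recall it, that proof also takes a regularized extremizer, extracts comparisons of quadratic forms from its Hessian, and uses complex analysis to interpolate to a weight adapted to a thermal state. Credit for that scheme in the entropic setting belongs there, and we use no result from it. For Schatten norms the inputs interact in the Hessian, and each has its own family of weights, depending on its exponent. Theorem~\ref{t:interp} is designed to handle these two features.

\section{Notation and preliminaries}\label{s:prelim}

\subsection{Schatten classes and Schwartz operators}
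We write $\cS_p$ for the Schatten class. An exponent $p$ will be encoded by
\[
\theta=1/p,\qquad \alpha=1-\theta,
\]
and the relation $\alpha+\theta=1$ is in force throughout, with or without subscripts.

Let $1<p<\infty$, and let $X\ge0$ have $\norm X_p=1$. The unique norming functional of $X$ is $U\mapsto\Tr(X^{p-1}U)$. Suppose also that $X$ is injective, with eigenvalues $x_k$. Let $U$ be self-adjoint, with finitely many non-zero entries in an eigenbasis of $X$, and with $\Tr(X^{p-1}U)=0$. The formula for the derivative of a matrix function \cite[\S V.3]{Bha} gives
\begin{equation}\label{eq:DK}
\norm{X+sU}_p=1+\frac{s^2}2\sum_{k,k'}\frac{x_k^{p-1}-x_{k'}^{p-1}}{x_k-x_{k'}}\,|U_{kk'}|^2+O(s^3)\qquad(s\in\R,\ s\to0).
\end{equation}
Here and below, quotients are extended by continuity.

Let $\Sch$ be the space of \emph{Schwartz operators}, those whose matrices in the number basis decrease rapidly \cite{KKW}. It lies in $\cS_1$. It is stable under adjoints, and under multiplication on either side by $a_l$, $a_l^*$ and $e^{-sN}$ for $s\ge0$. If $X\in\Sch$ then $f^t_X$ is a Schwartz function.

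\subsection{Complete Bernstein functions}
A \emph{complete Bernstein function} is, for us, a holomorphic function $\varphi$ on $\C\setminus(-\infty,0]$ which is positive on $(0,\infty)$ and has $\Im\varphi\ge0$ on the upper half-plane. Such a function has a representation
\begin{equation}\label{eq:loewner}
\varphi(x)=\int_{[0,1]}\Big(u+\frac{1-u}x\Big)^{-1}d\sigma(u)
\end{equation}
with $\sigma$ a finite positive measure, and $x/\varphi(x)$ is again a complete Bernstein function \cite[Chapters 6 and 7]{SSV}. By \eqref{eq:loewner}, $x'\varphi(x/x')$ is non-decreasing in each of $x,x'>0$.

We shall also use that $x\coth x$ is increasing and convex on $(0,\infty)$. In particular, $\sinh(av)/\sinh(bv)$ is strictly decreasing in $|v|$ when $0<a<b$.

\section{The fusion rule and a derivation}\label{s:fusion}

The following facts are standard; see \cite[Chapter 1]{Fol}. We have $\pi_t(\zeta)\pi_t(\zeta')=e^{it\Im(\zeta\cdot\bar\zeta')}\pi_t(\zeta+\zeta')$. By the Stone--von Neumann theorem, every continuous unitary solution of this relation is a multiple of $\pi_t$. If $Z^{\mathsf T}$ is the transpose of $Z$ in the number basis, then
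\begin{equation}\label{eq:parseval}
\int f^1_X f^{-1}_Z\,d\zeta=\Tr(XZ^{\mathsf T}),\qquad f^t_{\omega_E}(\zeta)=e^{-|t|(2E+1)|\zeta|^2/2}.
\end{equation}
For $X\in\cS_1$ the function $f^t_X$ is bounded and square-integrable, so the integral defining $\Lambda_\nu$ converges. By \eqref{eq:parseval},
\begin{equation}\label{eq:thermal}
\Lambda_\nu(\omega_{E_1},\dots,\omega_{E_m})=2^n\Big(\nu+\sum_i|t_i|(2E_i+1)\Big)^{-n}.
\end{equation}

\begin{lem}[Positivity]\label{l:positive}
If $\nu>|t_*|$, there is a bounded, positive, injective operator $\Gamma$ such that $\Lambda_\nu(X_1,\dots,X_m)=\Tr[\Gamma(X_1\otimes\dots\otimes X_m)]$.
\end{lem}

\begin{proof}
Let $\Pi=\pi_{t_1}\otimes\dots\otimes\pi_{t_m}$ and $\Gamma=\int e^{-\nu|\zeta|^2/2}\,\Pi(\zeta)\,d\zeta$. If $t_*=0$ then $\Pi$ is a unitary representation of the abelian group $\C^n$. The Fourier transform of a Gaussian is strictly positive, so the spectral theorem gives the result. If $t_*\ne0$ then $\Pi$ is equivalent to $\pi_{t_*}\otimes I$. By \eqref{eq:parseval}, $\Gamma$ is then equivalent to $|t_*|^{-n}\omega_E\otimes I$, where $2E+1=\nu/|t_*|>1$.
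\end{proof}

Fix a mode $l$, and consider the derivation $\partial=-2\,\partial/\partial\bar\zeta_l$. Given $t\ne0$, put $b=|t|^{-1/2}a_l$ if $t>0$, and $b=|t|^{-1/2}a_l^*$ if $t<0$. Let $y\ne0$ have the sign of $t$. For $\beta\in\R$ and $X\in\Sch$, define
\[
\Delta_\beta X=e^{\beta y}\,bX-e^{-\beta y}\,Xb .
\]

\begin{lem}[The derivation on the Fourier side]\label{l:derivation}
Let $\eps>0$ and $R=e^{-\eps|y|N}$. If $\beta+\eps\ne0$ and $X\in\Sch$, then
\[
\big(\partial-t\coth((\beta+\eps)y)\,\zeta_l\big)f^t_{RXR}=\frac{t}{\sinh((\beta+\eps)y)}\,f^t_{R(\Delta_\beta X)R}.
\]
\end{lem}

\begin{proof}
On Schwartz vectors, $D=D(\zeta)$ satisfies
\[
\zeta_lD=[a_l,D],\quad \bar\zeta_lD=[a_l^*,D],\quad -2\frac{\partial D}{\partial\bar\zeta_l}=a_lD+Da_l,\quad 2\frac{\partial D}{\partial\zeta_l}=a_l^*D+Da_l^* .
\]
For either sign of $t$ and $Y\in\Sch$, it follows that $\zeta_lf^t_Y=f^t_{Yb-bY}$ and $\partial f^t_Y=t\,f^t_{bY+Yb}$. Hence
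\[
(\partial-c\,\zeta_l)f^t_Y=f^t_{(t+c)bY+(t-c)Yb}\qquad(c\in\R).
\]
For $c=t\coth u$ we have $t\pm c=\pm te^{\pm u}/\sinh u$. Now take $u=(\beta+\eps)y$ and $Y=RXR$, and use $Rb=e^{\eps y}bR$.
\end{proof}

\section{Identifying the maximizer}\label{s:max}

For $0<\alpha<1$ and $v,y\in\R$, define
\[
h_\alpha(v)=\frac{\sinh\alpha v}{\sinh\theta v},\qquad
A_\alpha(v)=e^{\theta v}\,\frac{\sinh\alpha v}{\sinh v},\qquad
T_\alpha(v,y)=\Big(1+\frac{h_\alpha(v-y)}{h_\alpha(v)h_\alpha(y)}\Big)^{-1}.
\]
These functions are positive and continuous. The function $h_\alpha(v)$ is even in $v$ and strictly increasing in $\alpha$. The addition formulas give
\begin{gather}
A_\alpha(v)=\Big(1+\frac{e^{-v}}{h_\alpha(v)}\Big)^{-1}=\frac{\coth\theta v+1}{\coth\theta v+\coth\alpha v},\label{eq:A}\\
1-A_\alpha(v)=A_{1-\alpha}(-v),\qquad 1-T_\alpha(v,y)=T_{1-\alpha}(-v,-y).\label{eq:complement}
\end{gather}

\begin{thm}[Interpolation]\label{t:interp}
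Let $\cE_1,\dots,\cE_m$ be subspaces of a finite-dimensional Hilbert space $\cK$, with orthogonal projections $P_i$. Let $V_i$ be a self-adjoint operator on $\cE_i$, let $0<\alpha_i<1$, and let $y_i\in\R\setminus\{0\}$. Suppose that, for each choice of the common sign,
\[
\sum_iA_{\alpha_i}(\pm V_i)P_i\le I\qquad\text{and}\qquad\sum_iA_{\alpha_i}(\pm y_i)\le1 .
\]
Then $\sum_iT_{\alpha_i}(V_i,y_i)P_i\le I$.
\end{thm}

We postpone the proof to Section~\ref{s:interp}, and first use the theorem to solve a damped version of our problem.

\begin{prop}\label{p:damped}
Let $\nu>|t_*|$ and $0<\eps<\alpha_i<1$, and let $y_i\neq0$ have the sign of $t_i$. Put
\[
c_i=t_i\coth((\theta_i+\eps)y_i),\qquad c_i'=t_i\coth((\alpha_i-\eps)y_i),\qquad R_i=e^{-\eps|y_i|N}.
\]
Suppose that $c_i'=\nu+\sum_{j\ne i}c_j$ for every $i$, and that $\sum_iA_{\alpha_i}(\pm y_i)\le1$. Then the form
\[
L(X_1,\dots,X_m)=\Lambda_\nu(R_1X_1R_1,\dots,R_mX_mR_m)
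\]
attains its norm on $\prod_i\cS_{1/\theta_i}$ at positive multiples of the operators $e^{-2\theta_i|y_i|N}$.
\end{prop}

\begin{proof}
\emph{Step 1: a regular maximizer.} By Lemma~\ref{l:positive}, $L(X_1,\dots,X_m)=\Tr[\Gamma'\bigotimes_iX_i]$ with $\Gamma'$ positive, injective and trace class. By the Cauchy--Schwarz inequality,
\[
|L(X_1,\dots,X_m)|^2\le L(|X_1|,\dots,|X_m|)\,L(|X_1^*|,\dots,|X_m^*|),
\]
so positive operators suffice to compute the norm. The map $X\mapsto R_iXR_i$ from $\cS_{p_i}$ to $\cS_1$ is compact, as one sees by truncating $R_i$. Since $\cS_{p_i}$ is reflexive, the norm is attained at positive operators $X_i$ of norm $1$. Rescale $L$ to have norm $1$, and write $X_i=\rho_i^{\theta_i}$ with $\Tr\rho_i=1$.

Let $L_i(W)$ be the value of $L$ when $X_i$ is replaced by $W$. For $i\ne j$, let $L_{ij}(W,W')$ be its value when $X_i$ is replaced by $W$ and $X_j$ by $W'$. Since $L_i$ is a norming functional of $X_i$,
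\begin{equation}\label{eq:EL}
L_i(W)=\Tr(\rho_i^{\alpha_i}W).
\end{equation}
Taking $W$ positive of rank one shows that $\rho_i$ is injective and that $\rho_i^{\alpha_i}\le CR_i^2$.

For every $s>0$ there are therefore $C_s,\eps_s>0$ with $\rho_i^s\le C_se^{-\eps_sN}$. For $s\le\alpha_i$ this is the L\"owner--Heinz inequality, and for $s\geq\alpha_i$ it follows from $\rho_i\le I$. The entries of the positive operator $\rho_i^s$ thus decay exponentially, so $\rho_i^s\in\Sch$. In particular the eigenvectors of $\rho_i$ are Schwartz vectors.

We now use matrices with respect to an eigenbasis of $\rho_i$. Suppressing $i$, denote the eigenvalues by $\varrho_k>0$, and put $v_{kk'}=\frac12\log(\varrho_k/\varrho_{k'})$. For a positive function $g$ on $\R$, write
\[
[U;g]_i=\sum_{k,k'}(\varrho_k\varrho_{k'})^{(\alpha_i-\theta_i)/2}\,g(v_{kk'})\,|U_{kk'}|^2 .
\]
For a tuple $U=(U_i)$ of trace-class operators, put
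\[
Q(U)=\sum_{i\ne j}L_{ij}(U_i^*,U_j).
\]
This is a Hermitian quadratic form, continuous for the trace norm, and $Q(U^*)=Q(U)$. Call $U$ \emph{centred} if $\Tr(\rho_i^{\alpha_i}U_i)=0$ for all $i$. Call it \emph{finite} if each $U_i$ has finitely many non-zero entries.

\smallskip\noindent
\emph{Step 2: three bounds on $Q$.} We claim that for finite centred $U$,
\begin{equation}\label{eq:three}
-\sum_i[U_i;e^{\pm v}]_i\ \le\ Q(U)\ \le\ \sum_i[U_i;h_{\alpha_i}]_i .
\end{equation}
If the $U_i$ are self-adjoint, then $L(X_1+sU_1,\dots,X_m+sU_m)=1+\frac12s^2Q(U)+O(s^3)$. This is at most $\prod_i\norm{X_i+sU_i}_{p_i}$. The upper bound now follows from \eqref{eq:DK}, because
\[
\frac{\varrho_k^\alpha-\varrho_{k'}^\alpha}{\varrho_k^\theta-\varrho_{k'}^\theta}=(\varrho_k\varrho_{k'})^{(\alpha-\theta)/2}h_\alpha(v_{kk'}).
\]
For general $U$, each side of the upper bound is the sum of its values at the self-adjoint tuples $\Re U$ and $\Im U$.

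For the lower bounds, let $Z$ be the sum of the finite-rank operators $U_iX_i^{-1}$, each acting on its own tensor factor. Then $Z(\bigotimes_iX_i)Z^*\ge0$. Pairing with $\Gamma'$ and using \eqref{eq:EL}, we obtain
\[
0\le Q(U)+\sum_i\Tr(\rho_i^{\alpha_i}U_iX_i^{-1}U_i^*)=Q(U)+\sum_i[U_i;e^v]_i .
\]
Replacing $U$ by $U^*$ gives the other sign.

\smallskip\noindent
\emph{Step 3: interpolation.} Fix $J$. Let $\cE_i$ be the space of matrices $U_i$ supported on the first $J$ eigenvectors and satisfying $\Tr(\rho_i^{\alpha_i}U_i)=0$, with squared norm $[U_i;h_{\alpha_i}]_i$. Entrywise multiplication by $v_{kk'}$ annihilates the diagonal, so it defines a self-adjoint operator $V_i$ on $\cE_i$.

By \eqref{eq:three}, the form $\sum_i\norm{U_i}^2-Q(U)$ on $\bigoplus_i\cE_i$ is positive semidefinite. Let $\cK$ be the associated quotient Hilbert space. Since $Q$ vanishes on each summand, each $\cE_i$ embeds isometrically in $\cK$. For positive functions $g_i$, we have
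\[
\sum_ig_i(V_i)P_i\le I\quad\Longleftrightarrow\quad \Big\|\sum_iU_i\Big\|_{\cK}^2\le\sum_i\langle g_i(V_i)^{-1}U_i,U_i\rangle\ \text{ for all }U,
\]
since both sides say that $(U_i)\mapsto\sum_ig_i(V_i)^{1/2}U_i$ is a contraction from the orthogonal direct sum into $\cK$. By \eqref{eq:A}, the lower bounds in \eqref{eq:three} therefore say that $\sum_iA_{\alpha_i}(\mp V_i)P_i\le I$. Applying Theorem~\ref{t:interp} and translating back, we get
\begin{equation}\label{eq:lower}
-Q(U)\le\sum_i\Big[U_i;\frac{h_{\alpha_i}(v-y_i)}{h_{\alpha_i}(y_i)}\Big]_i
\end{equation}
for finite centred $U$.

This extends to all centred trace-class tuples. Indeed, truncate each $U_i$ to the first $J$ eigenvectors, and correct its first diagonal entry to keep it centred. As $J\to\infty$ the corrections tend to $0$, the left side converges by continuity, and the right side converges by monotone convergence.

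\smallskip\noindent
\emph{Step 4: the Leibniz rule.} Fix a mode $l$. Using $t_i$ and $y_i$ to define $b$ and $\Delta_\beta$ in the $i$-th factor, set
\[
U_i=\frac{t_i\,\Delta_{\theta_i}(\rho_i^{\theta_i})}{\sinh((\theta_i+\eps)y_i)},\qquad
U_i'=\frac{t_i\,\Delta_{\alpha_i}(\rho_i^{\alpha_i})}{\sinh((\alpha_i-\eps)y_i)} .
\]
Both belong to $\Sch$. We claim that
\begin{equation}\label{eq:leibniz}
\sum_{j\ne i}L_{ij}(W,U_j)=-\Tr(WU_i')\qquad(W\in\Sch).
\end{equation}
Put $f_j=f^{t_j}_{R_jX_jR_j}$ and $f=f^{t_i}_{R_iWR_i}$. By Lemma~\ref{l:derivation}, replacing $X_j$ by $U_j$ replaces $f_j$ by $(\partial-c_j\zeta_l)f_j$. The Leibniz rule and integration by parts show that, up to the constant used to rescale $L$, the left side of \eqref{eq:leibniz} is
\[
\int e^{-\nu|\zeta|^2/2}f\cdot\Big(\partial-\sum_{j\ne i}c_j\zeta_l\Big)\prod_{j\ne i}f_j\,d\zeta
=-\int e^{-\nu|\zeta|^2/2}\,\big((\partial+c_i'\zeta_l)f\big)\prod_{j\ne i}f_j\,d\zeta .
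\]
Now use Lemma~\ref{l:derivation} with $\beta=-\alpha_i$, followed by \eqref{eq:EL}. The left side of \eqref{eq:leibniz} becomes
\[
\frac{t_i}{\sinh((\alpha_i-\eps)y_i)}\Tr(\rho_i^{\alpha_i}\Delta_{-\alpha_i}W),
\]
which equals $-\Tr(WU_i')$ by cyclicity of the trace. This proves the claim.

The entries of $\Delta_\beta(\rho^\beta)$ are $2b_{kk'}(\varrho_k\varrho_{k'})^{\beta/2}\sinh(\beta(y-v_{kk'}))$. Consequently
\begin{equation}\label{eq:ratio}
(U_i')_{kk'}=r_i\,(\varrho_k\varrho_{k'})^{(\alpha_i-\theta_i)/2}\,\frac{h_{\alpha_i}(v_{kk'}-y_i)}{h_{\alpha_i}(y_i)}\,(U_i)_{kk'},
\qquad r_i=\frac{h_{\alpha_i}(y_i)}{h_{\alpha_i-\eps}(y_i)}>1 .
\end{equation}

\smallskip\noindent
\emph{Step 5: $U$ vanishes.} Put $z_i=\Tr(\rho_i^{\alpha_i}U_i)$ and $z=\sum_iz_i$. By \eqref{eq:ratio}, $\Tr(X_iU_i')=r_iz_i$. Taking $W=X_i$ in \eqref{eq:leibniz} gives $z-z_i=-r_iz_i$, that is, $z_i=-z/(r_i-1)$. Summing over $i$ forces $z=0$. Hence $U$ is centred.

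Let $e_i$ be the $i$-th term on the right of \eqref{eq:lower}. By \eqref{eq:ratio}, $r_ie_i=\Tr(U_i^*U_i')<\infty$. Taking $W=U_i^*$ in \eqref{eq:leibniz} and summing gives $-Q(U)=\sum_ir_ie_i$. But \eqref{eq:lower} says that $-Q(U)\le\sum_ie_i$. Since $r_i>1$, every $e_i$ is zero, so $U=0$.

This holds for each mode $l$. For either sign of $t_i$, the equation $U_i=0$ and its adjoint read
\[
a_lX_i=e^{-2\theta_i|y_i|}X_ia_l,\qquad X_ia_l^*=e^{-2\theta_i|y_i|}a_l^*X_i .
\]
The first shows that the vacuum is an eigenvector of $X_i$. The second then shows that $X_i$ is a multiple of $e^{-2\theta_i|y_i|N}$.
\end{proof}

Removing the damping, we find that every tuple of faithful thermal states is a global maximizer for suitable exponents.

\begin{thm}\label{t:tuple}
Let $\nu\ge|t_*|$ and $E_1,\dots,E_m>0$. Put $c_i=|t_i|(2E_i+1)$ and $c_i'=\nu+\sum_{j\ne i}c_j$. Define $y_i$ and $p_i=1/\theta_i\in(1,\infty)$ by
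\begin{equation}\label{eq:critical}
\theta_iy_i=\arcoth(c_i/t_i),\qquad\alpha_iy_i=\arcoth(c_i'/t_i).
\end{equation}
Then for all non-zero trace-class $X_i$,
\[
\frac{|\Lambda_\nu(X_1,\dots,X_m)|}{\prod_i\norm{X_i}_{p_i}}\le\frac{\Lambda_\nu(\omega_{E_1},\dots,\omega_{E_m})}{\prod_i\norm{\omega_{E_i}}_{p_i}} .
\]
\end{thm}

\begin{proof}
We have $c_i'>|t_*|+\sum_{j\ne i}|t_j|\ge|t_i|$, so \eqref{eq:critical} makes sense. Also $\omega_{E_i}$ is a multiple of $e^{-2\theta_i|y_i|N}$. With the $X_i$ and $E_i$ fixed, both sides of the inequality are continuous in $\nu$. We may therefore assume that $\nu>|t_*|$.

Let $S=\nu+\sum_jc_j$, which equals $c_i+c_i'$ for each $i$. By \eqref{eq:A}, $A_{\alpha_i}(\pm y_i)=(c_i\pm t_i)/S$. Hence
\[
\sum_iA_{\alpha_i}(\pm y_i)=1-\frac{\nu\mp t_*}S<1 .
\]
For small $\eps>0$, Proposition~\ref{p:damped} therefore applies with $\alpha_i+\eps$ and $\theta_i-\eps$ in place of $\alpha_i$ and $\theta_i$. Let $\eps\to0$ in the resulting inequality. Then $R_iX_iR_i\to X_i$ in $\cS_1$ and all the norms converge, which gives the result.
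\end{proof}

\section{An interpolation theorem for quadratic forms}\label{s:interp}

To prove Theorem~\ref{t:interp}, we shall build $T_\alpha(v,y)$ from the four numbers $A_\alpha(\pm v)$, $A_\alpha(\pm y)$ by operations which preserve operator inequalities. For fixed $\alpha$, write $A_\alpha(\pm v)=M(v)\pm\delta(v)$ and $G^2=M^2-\delta^2$. Thus
\[
2M(v)=1-\frac{\sinh(1-2\alpha)v}{\sinh v},\qquad
\delta(v)=\frac1{\coth\theta v+\coth\alpha v},\qquad
G(v)=\frac{\sinh\alpha v}{\sinh v}.
\]

\begin{lem}\label{l:chord}
Let $\mu=\frac12(M(v)+M(y))$ and $d=\frac12(\delta(v)+\delta(y))$. If $\alpha<\frac12$ and $|v|\ne|y|$, then
\begin{equation}\label{eq:chord}
T_\alpha(v,y)=\mu-\frac{d^2}{\mu+s_\alpha(v,y)},\qquad s_\alpha(v,y)=\frac{G(y)^2-G(v)^2}{2M(v)-2M(y)}>0 .
\end{equation}
If $\alpha\le\frac12$, then $T_\alpha(v,y)\le\mu$ for all $v,y$.
\end{lem}

\begin{proof}
Let $\alpha<\frac12$. Then $G$ decreases and $M$ increases strictly with $|v|$, so $s_\alpha>0$. By continuity we may assume that $v,y\ne0$. Since
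\[
\frac{h_\alpha(v-y)}{h_\alpha(v)h_\alpha(y)}=\frac{\coth\alpha v-\coth\alpha y}{\coth\theta v-\coth\theta y}
\qquad\text{and}\qquad\coth\theta v=\frac{M(v)}{\delta(v)},
\]
we have
\[
T_\alpha(v,y)=\frac{M(v)\delta(y)-M(y)\delta(v)}{\delta(y)-\delta(v)}=\mu-2d^2\,\frac{M(v)-M(y)}{\delta(v)^2-\delta(y)^2}.
\]
Substituting $\delta^2=M^2-G^2$ gives \eqref{eq:chord}. The last assertion follows by continuity.
\end{proof}

This already suffices when all $\alpha_i\le\frac12$. For the remaining case we must understand the difference quotient $s_\alpha$.

\begin{lem}\label{l:F}
Let $0<\alpha<\frac12$. There is a holomorphic function $F$ on $\C\setminus(-\infty,0]$ such that $F(G(v)^2)=1-2M(v)$ for real $v$, and $1/F'$ is a complete Bernstein function.
\end{lem}

\begin{proof}
The function $k(v)=1/G(v)=\sinh v/\sinh\alpha v$ is even, and holomorphic near the strip $|\Im v|\le\pi$. For $v=\xi+i\eta\neq0$ in this strip, $\Re k(v)$ has the sign of
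\[
\sinh\xi\,\sinh\alpha\xi\,\cos\eta\,\cos\alpha\eta+\cosh\xi\,\cosh\alpha\xi\,\sin\eta\,\sin\alpha\eta .
\]
This is positive for $|\eta|\le\pi/2$. For $\pi/2<\eta\le\pi$ it has the sign of $\phi(\eta)-\tanh\xi\tanh\alpha\xi$, where $\phi(\eta)=-\tan\eta\tan\alpha\eta$.

We check that $\phi'<0$. At $\eta=\pi$ this is immediate. On $(\pi/2,\pi)$, logarithmic differentiation reduces it to $\alpha|\sin2\eta|<\sin2\alpha\eta$. If $2\alpha\eta\le\pi/2$, then $\sin2\alpha\eta\ge4\alpha\eta/\pi>\alpha$. Otherwise $\pi/2<2\alpha\eta<\eta$, so $\sin2\alpha\eta>\sin\eta\ge\frac12|\sin2\eta|$.

Since $\phi(\pi)=0$ and $\phi(\pi/2\theta)=1$, the function $\eta(\xi)=\phi^{-1}(\tanh\xi\tanh\alpha\xi)$ is even and analytic. It decreases from $\pi$ to $\pi/2\theta$ as $|\xi|$ increases. Let
\[
\Omega=\{\xi+i\eta:\ |\eta|<\eta(\xi)\}.
\]
Then $\Re k>0$ on $\Omega$, $\Re k=0$ on $\partial\Omega$, and $|k|\to\infty$ at infinity. So $k$ is a proper map of $\Omega$ onto the right half-plane. Its only zeros in $\overline\Omega$ are the simple zeros $\pm i\pi$, so values near $0$ have at most two preimages. As $k$ is even, it has degree two, with fibres $\{v,-v\}$. The formula
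\begin{equation}\label{eq:Fdef}
F(k(v)^{-2})=\frac{\sinh(1-2\alpha)v}{\sinh v}=1-\frac{2\cosh\theta v}{k(v)}\qquad(v\in\Omega)
\end{equation}
therefore defines a holomorphic function on $\C\setminus(-\infty,0]$. By symmetry it is real on $(0,\infty)$. As $z\to0$ we have $|\xi|\to\infty$, so $F(z)\to0$. As $z\to\infty$ we have $v\to\pm i\pi$, so $F(z)=O(|z|^{1/2})$.

Next we find the boundary values of $\Im F$. Let $v=\xi+i\eta$ with $\xi>0$ and $\eta=\eta(\xi)$, and write $k(v)=i\tau$. Taking real parts in $\sinh v=i\tau\sinh\alpha v$ gives
\[
\tau=-\frac{\sinh\xi\,\cos\eta}{\cosh\alpha\xi\,\sin\alpha\eta}>0 .
\]
By Hopf's boundary lemma and the Cauchy--Riemann equations, $\tau$ is strictly monotone along this curve. Hence it increases from $0$ to $\infty$ with $\xi$. As $z$ tends to $-\tau^{-2}$ from the upper half-plane, $k$ tends to $-i\tau$, and its preimages tend to $\pm\bar v$. By \eqref{eq:Fdef}, $\Im F(z)$ tends to
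\[
-\frac2\tau\cosh\theta\xi\,\cos\theta\eta=\frac{2}{(\tanh\alpha\xi+\tanh\theta\xi)\,(\cot\alpha\eta-\tan\theta\eta)} .
\]
Here $0<\alpha\eta<\pi/2<\theta\eta<\pi$, so both factors in the denominator are positive. Both increase with $\xi$, because $\eta(\xi)$ decreases. The point $-\tau^{-2}$ also increases with $\xi$.

Thus $\Im F$ extends continuously to the closed upper half-plane, with growth $O(1+|z|^{1/2})$, and its boundary values are non-negative and non-increasing on $\R$. Apply the Phragm\'en--Lindel\"of principle to $\Im F(z)$, and to $\Im F(z)-\Im F(z+u)$ for $u>0$. It gives $\Im F>0$ and $\Im F'\le0$ in the upper half-plane. The first inequality implies that $F'>0$ on $(0,\infty)$. With the second, this shows that $F'$ has no zeros and that $1/F'$ is a complete Bernstein function.
\end{proof}

To make Lemma~\ref{l:F} homogeneous we use a multiple of the power difference mean; compare \cite{HK}. For $x,x'>0$, put
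\[
\kappa_\alpha(x,x')=\frac{x^{1+\gamma}-x'^{\,1+\gamma}}{x^\gamma-x'^{\,\gamma}},\qquad\gamma=\frac\alpha{1-\alpha}.
\]

\begin{lem}\label{l:kappa}
\begin{enumerate}
\item[\rm(i)] $\kappa_\alpha(x,x')$ is strictly decreasing in $\alpha$. It equals $1$ exactly when $(x,x')=(A_\alpha(v),A_\alpha(-v))$ for some $v\in\R$.
\item[\rm(ii)] If $\alpha\le\beta$, then $\kappa_\beta(A_\alpha(v),A_\alpha(-v))$ is non-decreasing in $|v|$.
\item[\rm(iii)] If $\beta<\frac12$, then $\kappa_\beta(x,1)$ and $x/\kappa_\beta(x,1)$ are complete Bernstein functions.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\kappa_\alpha$ is homogeneous of degree one, and
\[
\kappa_\alpha(e^u,e^{-u})=\frac{\sinh(1+\gamma)u}{\sinh\gamma u}=\cosh u+\sinh u\,\coth\gamma u .
\]
This is strictly decreasing in $\gamma$, and equals $1/G(v)$ at $u=\theta v$. That proves (i).

By (i), the function in (ii) is $\kappa_\beta(e^u,e^{-u})/\kappa_\alpha(e^u,e^{-u})$ at $u=\theta v$. With $\chi(x)=x\coth x$, we have
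\[
u\,\frac{d}{du}\log\kappa_\alpha(e^u,e^{-u})=\chi(\gamma u+u)-\chi(\gamma u)\qquad(u>0).
\]
This increases with $\gamma$ since $\chi$ is convex, and (ii) follows.

For (iii), let $\gamma=\beta/(1-\beta)<1$. Then
\[
\kappa_\beta(x,1)=x+\Big(\gamma\int_0^1(ux+1-u)^{\gamma-1}\,du\Big)^{-1},
\]
and the integral maps the upper half-plane into the lower one.
\end{proof}

We now work in the setting of Theorem~\ref{t:interp}, and single out the last subspace.

\begin{dfn}[Admissible weights]
A \emph{weight} is a positive function $g$ on the disjoint union of $\spec V_1,\dots,\spec V_m$ and one further point $*$. It is \emph{admissible} if
\[
\sum_{i<m}g(V_i)P_i\ \le\ g(V_m)P_m+g(*)(I-P_m).
\]
\end{dfn}

Sums, positive multiples and positive pointwise limits of admissible weights are admissible. The next lemma is a version of the concavity of shorted operators and operator means \cite{AT,KA}.

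\begin{lem}\label{l:closure}
Let $g,g',s$ be admissible weights, and let $\varphi$ be a complete Bernstein function. Put $\mu=(g+g')/2$ and $d=(g-g')/2$. Then the following weights are admissible:
\[
\Big(\frac1g+\frac1{g'}\Big)^{-1},\qquad g'\,\varphi(g/g'),\qquad \mu-\frac{d^2}{\mu+s}.
\]
\end{lem}

\begin{proof}
A weight $g$ defines quadratic forms on $\cK$: the forms $g_i[x]$ of $g(V_i)P_i$ for $i<m$, and the form $g_0[x]$ of $g(V_m)P_m+g(*)(I-P_m)$. Admissibility means that $\sum_{i=1}^{m-1}g_i\le g_0$. By diagonalization, for each $i$ the forms of the first and third weights are
\[
\inf_{x'\in\cK}\big(g_i[x-x']+g_i'[x']\big)\qquad\text{and}\qquad
\inf_{x'\in\cK}\big(\tfrac12g_i[x+x']+\tfrac12g_i'[x-x']+s_i[x']\big).
\]
A sum of infima is at most the infimum of the sum, so these two weights are admissible. The second weight is obtained from weights of the first kind by \eqref{eq:loewner}.
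\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:interp}]
The scalar hypotheses imply that $\sum_iA_{\alpha_i}(\pm y_i)P_i\le I$. If all $\alpha_i\le\frac12$, average these two inequalities with the two operator hypotheses, and use the bound $T_\alpha\le\mu$ from Lemma~\ref{l:chord}.

Otherwise we may assume that $\alpha_m>\frac12$. Put $\beta=1-\alpha_m<\frac12$, and define weights $A^\pm$ and $B^\pm$ by the following table.
\[
\begin{array}{c|ccc}
 & v\in\spec V_i\ (i<m) & v\in\spec V_m & *\\ \hline
A^\pm & A_{\alpha_i}(\pm v) & A_\beta(\mp v) & 1\\
B^\pm & A_{\alpha_i}(\pm y_i) & A_\beta(\mp y_m) & A_\beta(\mp y_m)
\end{array}
\]
They are admissible, by the hypotheses and \eqref{eq:complement}. For $i<m$ we also have $A_{\alpha_i}(\pm y_i)\le A_\beta(\mp y_m)$. Since $\kappa_\beta$ is non-decreasing in both variables, $\kappa_\beta(A_{\alpha_i}(y_i),A_{\alpha_i}(-y_i))\le1$. Lemma~\ref{l:kappa}(i) then gives $\alpha_i\le\beta$.

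By Lemmas~\ref{l:kappa}(iii) and \ref{l:closure}, the weights
\[
\kappa_A=\kappa_\beta(A^+,A^-),\quad H_A=\frac{A^+A^-}{\kappa_A},\quad
\kappa_B=\kappa_\beta(B^+,B^-),\quad H_B=\frac{B^+B^-}{\kappa_B}
\]
are admissible. Let $F$ be the function of Lemma~\ref{l:F} for the parameter $\beta$. Lemma~\ref{l:kappa}(i) and homogeneity give, at every point,
\begin{equation}\label{eq:homog}
A^++A^-=\kappa_A\big(1-F(H_A/\kappa_A)\big),\qquad B^++B^-=\kappa_B\big(1-F(H_B/\kappa_B)\big).
\end{equation}
For $\kappa>0$, put
\[
\Psi(\kappa)=\frac{F(H_B/\kappa)-F(H_A/\kappa)}{H_B-H_A}=\int_0^1\frac1\kappa\,F'\Big(\frac{uH_A+(1-u)H_B}{\kappa}\Big)\,du .
\]
Since $1/F'$ is a complete Bernstein function, $\Psi$ is non-increasing in $\kappa$. For the same reason, when $\kappa=\kappa_B$ the reciprocal of the integrand is admissible for each $u$. Approximating the integral by Riemann sums and using Lemma~\ref{l:closure}, we see that $s=1/\Psi(\kappa_B)$ is admissible. Hence so is
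\[
T=\mu-\frac{d^2}{\mu+s},\qquad\text{where }\ \mu\pm d=\tfrac12(A^\pm+B^\pm).
\]

It remains to compare $T$ with the functions in the theorem. All the expressions involved are continuous in $v\in\R$, so we may suppose that $|v|\ne|y_i|$.

At $*$ we have $T\le\mu\le1$. On $\spec V_m$ we have $\kappa_A=\kappa_B=1$, so \eqref{eq:homog} gives $s=s_\beta(-v,-y_m)$. By \eqref{eq:chord} and \eqref{eq:complement}, $T=1-T_{\alpha_m}(v,y_m)$ there.

Now consider $\spec V_i$ with $i<m$. We claim that
\begin{equation}\label{eq:compare}
\frac1{s_{\alpha_i}(v,y_i)}=\frac{(A^++A^-)-(B^++B^-)}{B^+B^--A^+A^-}\ \ge\ \Psi(\min(\kappa_A,\kappa_B)).
\end{equation}
This is symmetric in $A$ and $B$, so assume that $|v|>|y_i|$. Then $A^+A^-<B^+B^-$, and $\kappa_A\ge\kappa_B$ by Lemma~\ref{l:kappa}(ii). Hence $H_A<H_B$, and
\[
0<B^+B^--A^+A^-=\kappa_BH_B-\kappa_AH_A\le\kappa_B(H_B-H_A).
\]
Since $F$ is increasing and $1-F(H_A/\kappa_A)>0$, \eqref{eq:homog} gives $A^++A^-\ge\kappa_B(1-F(H_A/\kappa_B))$. Therefore
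\[
(A^++A^-)-(B^++B^-)\ge\kappa_B\big(F(H_B/\kappa_B)-F(H_A/\kappa_B)\big)>0 .
\]
Dividing proves \eqref{eq:compare}. As $\Psi$ is non-increasing, it follows that $s_{\alpha_i}(v,y_i)\le s$. By \eqref{eq:chord}, $T_{\alpha_i}(v,y_i)\le T$.

The admissibility of $T$ now gives $\sum_{i<m}T_{\alpha_i}(V_i,y_i)P_i\le I-T_{\alpha_m}(V_m,y_m)P_m$, as required.
\end{proof}

\section{Arbitrary exponents, and consequences}\label{s:final}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By \eqref{eq:thermal}, the best constant is at least $K^n$. To study $K$, write
\begin{equation}\label{eq:w}
w_{1/\theta}(E)=(E+1)^{\alpha}\,\psi\Big(\theta,\frac E{E+1}\Big),\qquad\psi(\theta,x)=\Big(\frac{1-x^{1/\theta}}{1-x}\Big)^\theta .
\end{equation}
We have $1\le\psi\le\theta^{-\theta}$. So $\psi$ extends continuously to $[0,1]^2$, with $\psi(\theta,1)=\theta^{-\theta}$ and $\psi(0,x)=1$. It follows that $K<\infty$ exactly when $\sum_i\alpha_i\le1$, which we now assume.

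Suppose first that all $\alpha_i>0$, that $\sum_i\alpha_i<1$, and that $\nu>|t_*|$. Order the indices so that $|t_m|$ is largest. For $S>2|t_m|$ there is a unique $y_i$, of the sign of $t_i$, with
\[
t_i(\coth\theta_iy_i+\coth\alpha_iy_i)=S .
\]
The numbers $c_i=t_i\coth\theta_iy_i>|t_i|$ depend continuously on $S$. As $S\to\infty$ we have $c_i/S\to\alpha_i$, so $S-\sum_ic_i\to\infty$. As $S\downarrow2|t_m|$ we have $c_m\to|t_m|$, so
\[
\limsup\Big(S-\sum_ic_i\Big)\le|t_m|-\sum_{i<m}|t_i|\le|t_*|<\nu .
\]
Hence $S-\sum_ic_i=\nu$ for some $S$. For this $S$ the equations \eqref{eq:critical} hold, and Theorem~\ref{t:tuple} gives the inequality with constant $K^n$. Since $K$ is non-increasing in $\nu$, the case $\nu=|t_*|$ follows by dominated convergence.

For general $\alpha=(\alpha_i)$, put $\alpha^s=(1-s)\alpha+s\alpha^\circ$, where $\alpha^\circ_i=1/(m+1)$. The case just proved applies to $\alpha^s$ for $0<s<1$. By \eqref{eq:w} and the uniform continuity of $\log\psi$,
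\[
K(\alpha^s)\le(1+o(1))\,K(\alpha)^{1-s}K(\alpha^\circ)^s\qquad(s\to0).
\]
The Schatten norms of a trace-class operator are continuous in the exponent, so letting $s\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:young} and \ref{t:channel}]
Take $(t_1,t_2,t_3)=(\lambda,1-\lambda,-1)$, $\nu=0$, and exponents $(p,q,r')$. By \eqref{eq:star} and \eqref{eq:parseval},
\[
\Lambda_0(X,Y,Z)=\Tr[(X\star_\lambda Y)Z^{\mathsf T}],\qquad\omega_{E_1}\star_\lambda\omega_{E_2}=\omega_{E_0}.
\]
By duality, the best constant in Theorem~\ref{t:young} is the norm of $\Lambda_0$. By Theorem~\ref{t:main}, this norm can be computed on thermal triples. H\"older's inequality $\Tr(\omega_{E_0}\omega_{E_3})\le\norm{\omega_{E_0}}_r\norm{\omega_{E_3}}_{r'}$ then bounds it by the stated constant. Testing on thermal $X$ and $Y$ gives the reverse bound.

For Theorem~\ref{t:channel}, argue in the same way with $(t_1,t_2)=(\lambda,-1)$ and exponents $(p,q')$, using $\Lambda_\nu(X,Z)=\Tr[\Phi_{\lambda,\nu}(X)Z^{\mathsf T}]$.
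\end{proof}

For scale-invariant exponents the supremum can be evaluated, and the Babenko--Beckner constants appear.

\begin{cor}
If $1<p_i<\infty$ and $\sum_i1/p_i'=1$, then
\[
K=\prod_i\frac{p_i^{1/p_i}}{(p_i')^{1/p_i'}}\,|t_i|^{-1/p_i'}.
\]
\end{cor}

\begin{proof}
Choose $E_i$ with $|t_i|(2E_i+1)=S\alpha_i$, and let $S\to\infty$. By \eqref{eq:w}, the quotient defining $K$ tends to $\prod_i(\alpha_i/|t_i|)^{\alpha_i}\theta_i^{-\theta_i}$, which is the stated value. The exponents which \eqref{eq:critical} attaches to these $E_i$ are $p_i+O(1/S)$, so the quotient formed with those exponents has the same limit. Passing to the limit in Theorem~\ref{t:tuple} gives the matching upper bound.
\end{proof}

Letting the exponents tend to $1$ gives a statement about the von Neumann entropy $\Ent$. For $\lambda<1$ it is the entropy photon-number inequality \cite{GES,OAI}, for which we claim no priority. The derivation also covers the amplifier, and needs no assumption on the energy.

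\begin{cor}
Let $\sigma_1,\sigma_2$ be states on $n$ modes, and let $E_1,E_2\geq0$. If $\Ent(\sigma_i)\ge\Ent(\omega_{E_i})$ for $i=1,2$, then $\Ent(\sigma_1\star_\lambda\sigma_2)\ge\Ent(\omega_{E_1}\star_\lambda\omega_{E_2})$.
\end{cor}

\begin{proof}
Put $\sigma_0=\sigma_1\star_\lambda\sigma_2$, and let $E_0$ be as in Theorem~\ref{t:young}. Suppose first that $E_1,E_2>0$, and put $\beta_i=\arcoth(2E_i+1)$ for $i=0,1,2$. Apply Theorem~\ref{t:tuple} with $(t_i)=(\lambda,1-\lambda,-1)$, $\nu=0$ and $c_3=S$, and put $p_0=p_3'$. Duality and H\"older's inequality give
\[
\frac{\norm{\sigma_0}_{p_0}}{\norm{\omega_{E_0}}_{p_0}}\le\frac{\norm{\sigma_1}_{p_1}}{\norm{\omega_{E_1}}_{p_1}}\cdot\frac{\norm{\sigma_2}_{p_2}}{\norm{\omega_{E_2}}_{p_2}} .
\]
By \eqref{eq:critical}, as $S\to\infty$ we have $S/p_0'\to1/\beta_0$, and $S/p_i'\to|t_i|/\beta_i$ for $i=1,2$. For any state $\sigma$, $-p'\log\norm\sigma_p\to\Ent(\sigma)\in[0,\infty]$ as $p\downarrow1$. Hence, for arbitrary states $\sigma_1,\sigma_2$,
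\[
\frac{\Ent(\sigma_0)-\Ent(\omega_{E_0})}{\beta_0}\ge\sum_{i=1,2}|t_i|\,\frac{\Ent(\sigma_i)-\Ent(\omega_{E_i})}{\beta_i}.
\]
This proves the claim when $E_1,E_2>0$. If $E_0=0$ the claim is trivial. In the remaining cases, let the vanishing $E_i$ decrease to $0$ in the last inequality.
\end{proof}

\begin{rem}
For $(p,q,r)=(1,\infty,\infty)$ the constant in Theorem~\ref{t:young} is $|1-\lambda|^{-n}$. For $n=1$ this is the fibrewise form of the module inequality on which the derivation in \cite{CG} rests.
\end{rem}

We end with two questions which the argument leaves open. Lemma~\ref{l:derivation} lets us work with one mode at a time because the form $\Lambda_\nu$ has a phase symmetry, and general Gaussian channels have none.

\paragraph{Question 1.} Do Gaussian operators determine the $p\to q$ norm of every bosonic Gaussian channel?

\medskip
For exponents below $1$ the classical Young inequality reverses, and Gaussians remain extremal \cite{BL}. The compactness and duality used in Step~1 of Proposition~\ref{p:damped} are not available in that range.

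\paragraph{Question 2.} For $0<p,q,r<1$, do thermal states determine the best constant in $\norm{X\star_\lambda Y}_r\ge C\norm X_p\norm Y_q$ for positive $X$ and $Y$?

\end{document}
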